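\documentclass[11pt]{llncs}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{fullpage}

\newcommand{\expect}{{\mathbf{E}}}
\newcommand{\LP}{{\mathsf{LP}}}
\newcommand{\Race}{{\mathsf{Race}}}
\newcommand{\BR}{{\mathsf{BalancedRace}}}
\newcommand{\rnd}[1]{{\langle #1\rangle}}

\begin{document}

\title{A Randomized Online Algorithm for AdWords with General Bids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In the AdWords problem, queries arrive in an adversarial order and each
must be assigned at once to one of several bidders, none of whom pays
more than its budget in total. The optimal competitive ratio is $1-1/e$
when bids are tiny compared with budgets. For general bids the greedy
algorithm achieves $1/2$, and this has been improved only to $0.5016$ and
then to $0.504$. We give a randomized algorithm with competitive ratio
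greater than $0.532$ against an oblivious adversary. The guarantee holds
even with respect to the standard linear programming relaxation. The
analysis is a randomized reduction from arbitrary bids to bids worth half
of the budget or all of it, and every inequality in it can be checked by
hand. We do not determine the optimal ratio, and we show that analyses of
the same form cannot reach $0.568$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Consider a search engine that sells advertising space to a fixed set of
bidders, each with a daily budget. Whenever a query arrives, the engine
learns what every bidder would pay for it and must choose one of them
immediately. Taking the highest bid may exhaust a budget that is needed
later, for queries that nobody else wants. Mehta et al.~\cite{MSVV07}
called this the \emph{AdWords problem}. They showed that an online
algorithm can collect a $1-1/e$ fraction of the optimal revenue, and no
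more, provided that every bid is negligible compared with the bidder's
budget.

What can be achieved without that assumption is one of the central open
problems in online allocation~\cite{Mehta13}. For more than a decade
nothing was known to beat the ratio $1/2$ of the greedy algorithm. Huang,
Zhang and Zhang~\cite{HZZ20} then obtained $0.5016$, and Chen, Huang and
Sun~\cite{CHS24} obtained $0.504$, which is the best previous guarantee
known to us. The difficulty is that small and large bids call for
different remedies. Small bids do well because they add up. Large bids
waste one another, so a good algorithm must make its random decisions
about them negatively correlated. A single bidder may submit bids of
every size, and the analysis must credit both effects at once.

We raise the advantage over the greedy algorithm by a factor of eight,
giving an algorithm whose competitive ratio exceeds $0.532$. One step of our
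analysis resembles the method of Ashwinkumar and Kleinberg~\cite{AK09} for the
buyback problem. They solve \emph{structured} instances, in which the
values lie on a geometric scale. They then pass between arbitrary and
structured instances by random rounding and by a \emph{random filter},
a coin that trades the size of a bid against its probability without
changing the expectation. For AdWords the useful scale has only two
nonzero values, the whole budget and half of it. On that scale the
expected unspent budget has a closed form in which both of the effects
above are visible. Section~\ref{s:algo} contains the algorithm and its
analysis. Section~\ref{s:limit} bounds what any analysis of the same form
can achieve. The optimal competitive ratio remains unknown.

\paragraph{Adaptive adversaries.} The input is fixed before the algorithm
makes its random choices. Some such assumption is needed. AdWords
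contains online bipartite matching, for which deterministic algorithms
cannot beat $1/2$~\cite{KVV90}, and randomization gives no advantage
against an adaptive offline adversary~\cite{BBKTW94}.

\paragraph{Related work.} The primal-dual analysis of AdWords with small
bids is due to Buchbinder, Jain and Naor~\cite{BJN07}. For general bids,
Kapralov, Post and Vondr\'ak~\cite{KPV13} showed that no online algorithm
is $0.612$-competitive with respect to the standard linear program, which
is our benchmark. Panigrahi and Zhang~\cite{PZ26} recently showed that the
ratio is strictly below $1-1/e$ with respect to the true optimum as well.

The improvements in~\cite{HZZ20,CHS24} use \emph{online correlated
selection}, which Fahrbach et al.~\cite{FHTZ20} introduced for
edge-weighted matching with free disposal. For that problem the ratio was
raised to $0.5368$ by Blanc and Charikar~\cite{BC21}, and Farhadi and
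Hajiaghayi~\cite{FH26} report $0.6$. A bidder's value there is a maximum
rather than a truncated sum, so those ratios do not carry over to AdWords.

We borrow several ideas from this line of work. Separating large bids from
small ones comes from~\cite{HZZ20}. The formula that converts a rounding
guarantee $F$ into the ratio $1-\int_0^\infty e^{-y}F(y)\,dy$ is due to
Blanc and Charikar~\cite{BC21} and Gao et al.~\cite{GHHNYZ21}, and the same
route is taken for AdWords in~\cite{CHS24}. From~\cite{BC21} we also take
the idea of holding a tournament in which each bidder's strengths are
negatively dependent over time and are calibrated to prescribed winning
probabilities. Our Lemma~\ref{lem:filter} is an explicit three-point
version of that calibration. The contributions of this paper are the
rounding rule of Section~\ref{s:race} and its analysis by reduction to
structured bids.

\section{Preliminaries}
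\label{s:prelim}

We first state the problem, and then define the functions that appear in
our guarantee.

\subsection{The AdWords problem}

Bidder $j$ has a budget $B_j>0$. Queries $t=1,\ldots,T$ arrive one at a
time, and query $t$ reveals a bid $B_jb_{jt}$ for each $j$. The algorithm
irrevocably assigns the query to at most one bidder. If $Z_j$ is the sum
of $b_{jt}$ over the queries assigned to $j$, the revenue is
$\sum_j B_j\min\{1,Z_j\}$. Truncating a bid at the budget changes nothing,
so we assume $b_{jt}\in[0,1]$.

Let $\LP$ be the maximum of $\sum_{j,t}B_jb_{jt}z_{jt}$ over all $z\ge0$
that satisfy
\begin{equation}\label{eq:lp}
\sum_j z_{jt}\le1\ \text{ for all }t,\qquad
\sum_t b_{jt}z_{jt}\le1\ \text{ for all }j .
\end{equation}
Any assignment yields a feasible $z$ with the same revenue, by scaling
down the variables of each bidder with $Z_j>1$. Thus $\LP$ is at least the
offline optimum. An algorithm is \emph{$\Gamma$-competitive} if on every
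input its expected revenue is at least $\Gamma$ times the offline optimum.

\subsection{Some functions}

We write $v^+=\max\{v,0\}$. For $u,y\ge0$ let
\[
\Delta(u)=\tfrac87\ln\bigl(1+\tfrac78u\bigr),\qquad
S(y)=\max_{0\le\sigma\le0.26}\bigl(\sigma y-\tfrac54\sigma^2\bigr),\qquad
F(y)=e^{-y-S(y)} .
\]
Note that $\Delta(u)\le u$. We have $S(y)=y^2/5$ for $y\le0.65$ and
$S(y)=0.26y-0.0845$ for $y\ge0.65$. Our competitive ratio is
\begin{equation}\label{eq:gamma}
\Gamma=1-\int_0^\infty e^{-y}F(y)\,dy,
\qquad\text{which satisfies}\qquad 0.5322<\Gamma<0.5327 .
\end{equation}
The integral is evaluated in Appendix~\ref{app:numbers}.

We also use the convex function $D(v)=v-\ln(1+v)\ge0$, with
$D(-1)=\infty$. It satisfies $D(v)\le v^2/2\le D(-v)$ for $0\le v\le1$.

\section{A randomized algorithm for general bids}
\label{s:algo}

The algorithm divides each query fractionally among the bidders by a
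deterministic rule, and then rounds this division online. Two
observations guide the design.
\begin{enumerate}
\item If a bidder's spending is a sum of independent random variables with
values in $\{0,\frac12,1\}$, then its expected unspent budget is bounded
by a product with one factor for each variable.
\item There is an online rounding rule under which every bidder, whatever
its bids, does at least as well as such a sum. Moreover, the rule packs
many large bids into a single variable, where they cannot waste one
another.
\end{enumerate}

\subsection{Structured random variables}
\label{s:structured}

\begin{definition}
A random variable $V$ is \emph{structured} if it takes values in
$\{0,\frac12,1\}$. A number $a\ge0$ is \emph{admissible} for $V$ if
$2a\Pr[V=0]\le\Pr[V=\frac12]$. For $0\le\sigma<1$ and $m=\expect[V]$, let
\[
L_\sigma(V)\;=\;\inf_a\;\ln\frac{(1-m)\,e^{(1-\sigma)a}}{1+a}
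\;=\;\inf_a\;\bigl[-m-\sigma a+D(a)-D(-m)\bigr],
\]
where $a$ ranges over the admissible numbers.
\end{definition}

The number $a=\frac12\Pr[V=\frac12]$ is always admissible. It is at most
$m$, so $D(a)\le D(-m)$, and therefore
\begin{equation}\label{eq:basic}
L_\sigma(V)\le-\expect[V]-\tfrac\sigma2\Pr[V=\tfrac12].
\end{equation}

\begin{lemma}\label{lem:structured}
If $V_1,\ldots,V_k$ are independent and structured, then for
$0\le\sigma<1$,
\[
\ln\expect\Bigl[\bigl(1-\textstyle\sum_iV_i\bigr)^+\Bigr]
\le D(-\sigma)+\displaystyle\sum_iL_\sigma(V_i).
\]
\end{lemma}
\begin{proof}
Let $P_i=\Pr[V_i=0]$, $H_i=\Pr[V_i=\frac12]$ and
$R_i=1-\expect[V_i]=P_i+H_i/2$. If some $R_i$ is zero, both sides are
$-\infty$. Otherwise
\[
\expect\Bigl[\bigl(1-\textstyle\sum_iV_i\bigr)^+\Bigr]
=\displaystyle\prod_iP_i+\sum_i\frac{H_i}2\prod_{l\ne i}P_l
=Q\prod_iR_i ,
\]
where $Q$ is the probability that at most one of $k$ independent events,
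with probabilities $H_i/(2R_i)$, occurs. A number $a_i$ is admissible for
$V_i$ exactly when $a_i/(1+a_i)\le H_i/(2R_i)$. Making the events less
likely can only increase $Q$. Hence, for admissible $a_i$ with sum $a$,
\[
Q\le\frac{1+a}{\prod_i(1+a_i)} .
\]
Finally, the inequality $\ln v\le v-1$ at $v=(1-\sigma)(1+a)$ gives
$\ln(1+a)\le D(-\sigma)+(1-\sigma)a$. \qed
\end{proof}

\subsection{The rounding rule}
\label{s:race}

The rounding rule receives with each query $t$ a probability vector
$(x_{jt})_j$ and must choose one bidder. If $x_{jt}>0$, we call query $t$
\begin{itemize}
\item \emph{light} for $j$ if $b_{jt}\le\frac12$,
\item \emph{heavy} for $j$ if $b_{jt}>\frac12$ and $x_{jt}>\frac13$,
\item \emph{thin} for $j$ if $b_{jt}>\frac12$ and $x_{jt}\le\frac13$.
\end{itemize}
Each bidder draws an exponential clock of rate $x_{jt}$, and the earliest
clock wins. Different bidders are independent. The only correlation is
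among the clocks that one bidder uses for its thin queries.

To create it, each bidder keeps a private copy of $[0,\infty)$, cut into
\emph{cells} $[\frac i2,\frac{i+1}2)$. Every cell contains one uniformly
random \emph{mark}, independently of all other cells. The thin queries of
the bidder occupy consecutive intervals, starting from $0$. A thin query
with $x_{jt}=x$ gets an interval of length
\[
\lambda(x)=\frac{5x}{5+x}\le\frac5{16}.
\]
This interval meets at most two cells, so the number $K$ of marks in it is
$0$, $1$ or $2$. More marks will mean an earlier clock.

We write a clock as $-\ln(1-U)/x$, with $U$ uniform on $[0,1]$. Given
$U=u$, it beats independent exponential clocks of total rate $1-x$ with
probability
\[
\varphi(u)=(1-u)^{1/x-1},\qquad\text{and}\qquad
\int_0^c\varphi(u)\,du=x\bigl(1-(1-c)^{1/x}\bigr).
\]
The next lemma couples $U$ with $K$ so that each mark is worth $3/7$ of a
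win. We write $\nu(\varphi)$ for the mean of $\varphi$ under a
distribution $\nu$.

\begin{lemma}\label{lem:filter}
Consider a thin query with fraction $x$. Let $\lambda=\lambda(x)$ and
$\pi_k=\Pr[K=k]$. There are distributions $\nu_k$ on $[0,1]$, one for each
$k$ with $\pi_k>0$, such that
\begin{enumerate}
\item[(a)] $\sum_k\pi_k\nu_k$ is the uniform distribution;
\item[(b)] $\nu_k$ is stochastically nonincreasing in $k$;
\item[(c)] $\nu_k(\varphi)\ge q_k$, where $q_k=(\lambda+3k)/7$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the cells cut the interval into lengths $\ell$ and $\ell'$, where
$\ell'$ may be $0$. Then $\pi_2=4\ell\ell'\le\lambda^2$ and
$\pi_0=(1-2\ell)(1-2\ell')\le(1-\lambda)^2$, and both $\pi_0$ and $\pi_1$
are positive. Since $\expect[K]=2\lambda$, we have
$\sum_k\pi_kq_k=\lambda\le x$.

Begin with $\nu_2,\nu_1,\nu_0$ uniform on $[0,\pi_2]$, $[\pi_2,1-\pi_0]$
and $[1-\pi_0,1]$, respectively. Then (a) and (b) hold. In
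Appendix~\ref{app:filter} we check that for this choice
\begin{equation}\label{eq:tails}
\nu_2(\varphi)\ge q_2\quad(\text{if }\pi_2>0),\qquad\quad
\pi_1\nu_1(\varphi)+\pi_2\nu_2(\varphi)\ge\pi_1q_1+\pi_2q_2 .
\end{equation}

To \emph{filter} the pair $(k,k-1)$ with probability $\gamma$, let
$\bar\nu$ be the average of $\nu_k$ and $\nu_{k-1}$ with weights
proportional to $\pi_k$ and $\pi_{k-1}$. Replace each of the two
distributions $\nu$ by $(1-\gamma)\nu+\gamma\bar\nu$. This preserves (a).
It preserves (b) because $\bar\nu$ lies between the two in the stochastic
order. As $\gamma$ goes from $0$ to $1$, the value $\nu_k(\varphi)$ moves
linearly to $\bar\nu(\varphi)$.

If $\pi_2>0$, first filter the pair $(2,1)$. Here
\[
\bar\nu(\varphi)\le\frac{x}{1-\pi_0}\le\frac{x}{\lambda(2-\lambda)}
\le\frac{16}{15}\cdot\frac{16}{27}<q_2 ,
\]
so we can choose $\gamma$ to make $\nu_2(\varphi)=q_2$. The second
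inequality in~\eqref{eq:tails} is unaffected. Whether or not $\pi_2>0$, it
now says that $\nu_1(\varphi)\ge q_1$.

Next filter the pair $(1,0)$. The overall mean of $\varphi$ is $x<q_2$, so
here $\bar\nu(\varphi)\le x<q_1$, and we can make $\nu_1(\varphi)=q_1$.
Now $\nu_0(\varphi)\ge q_0$ follows from
$\sum_k\pi_k\nu_k(\varphi)=x\ge\sum_k\pi_kq_k$. \qed
\end{proof}

\begin{algorithm}[h]
\caption{Rounding Rule $\Race$}
\begin{algorithmic}[1]
\STATE For each bidder, place an independent uniform mark in every cell.
\FORALL{queries $t$, in order of arrival,}
\FORALL{bidders $j$ with $x_{jt}>0$}
\IF{$t$ is thin for $j$}
\STATE Let $K_{jt}$ be the number of marks in $j$'s next interval of
length $\lambda(x_{jt})$.
\STATE Draw $U_{jt}$ from the distribution $\nu_{K_{jt}}$ of
Lemma~\ref{lem:filter}.
\ELSE
\STATE Draw $U_{jt}$ uniformly from $[0,1]$.
\ENDIF
\ENDFOR
\STATE Among these bidders, assign $t$ to the one with the smallest clock
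$-\ln(1-U_{jt})/x_{jt}$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

All draws use fresh randomness, and a mark need only be sampled when its
cell is first reached. For a single query the clocks are independent
exponentials, by (a). Thus $t$ goes to $j$ with probability exactly
$x_{jt}$.

\subsection{The reduction to structured bids}
\label{s:reduction}

Throughout this subsection the bids and the vectors $(x_{jt})_j$ are fixed
in advance. We also fix a bidder $j$ and omit it from the notation. For a
thin query $t$, let $\lambda_t=\lambda(x_t)$, and let $\ell_{Ct}$ be the
length of the part of its interval that lies in cell $C$. We consider only
cells in which some $\ell_{Ct}$ is positive.

We round a bid $b$ to a structured variable $\rnd b$ with mean $b$. If
$b\le\frac12$, then $\rnd b$ is $\frac12$ with probability $2b$ and $0$
otherwise; this is a bid of $\frac12$ passed through the filter
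of~\cite{AK09}. If $b>\frac12$, then $\rnd b$ is $\frac12$ with
probability $2(1-b)$ and $1$ otherwise. These coins appear only in the
analysis.

\begin{lemma}\label{lem:reduction}
Under $\Race$ we have $\expect[(1-Z)^+]\le\expect[(1-W)^+]$, where $W$ is
the sum of the following independent structured variables.
\begin{itemize}
\item For each light or heavy query $t$, a variable $V_t$ that equals
$\rnd{b_t}$ with probability $x_t$.
\item For each thin query $t$, a variable $V_t$ that equals $\rnd{b_t}$
with probability $\lambda_t/7$.
\item For each cell $C$, a variable $V_C$ that selects at most one thin
query, taking $t$ with probability $6\ell_{Ct}/7$, and then equals
$\rnd{b_t}$.
\end{itemize}
Each variable equals $0$ with the remaining probability.
\end{lemma}
\begin{proof}
The function $\psi(z)=(1-z)^+$ is convex and nonincreasing on the real
line. We use the following standard fact. Let $c_1,\ldots,c_k$ be all
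nonnegative or all nonpositive. Let $\xi_1,\ldots,\xi_k$ be indicators of
disjoint events, and let $\xi'_1,\ldots,\xi'_k$ be independent indicators
with the same means. Then, for every $z$,
\begin{equation}\label{eq:exclusive}
\expect\,\psi\Bigl(z+\sum_ic_i\xi_i\Bigr)\le
\expect\,\psi\Bigl(z+\sum_ic_i\xi'_i\Bigr).
\end{equation}
Indeed, convexity gives
$\psi(z+\sum_ic_i\xi_i)\ge\psi(z)+\sum_i\xi_i(\psi(z+c_i)-\psi(z))$ for
every $\xi\in\{0,1\}^k$, with equality when at most one $\xi_i$ is $1$. We
now modify $Z$ in three steps, none of which decreases $\expect\,\psi(Z)$.

\emph{Step 1: the other bidders.} By Lemma~\ref{lem:filter}(b) and the
quantile coupling, the clock of a bidder $i$ at a thin query $t$ can be
written as a function of $K_{it}$ and an independent seed, nonincreasing
in $K_{it}$. Here $K_{it}=\sum_C\xi_{Ct}$, where $C$ ranges over the cells
of $i$ and $\xi_{Ct}$ indicates that the mark of $C$ lies in the interval
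of $t$.

Take one cell $C$ of a bidder $i\ne j$, and condition on all seeds, all
other draws and the indicators of all other cells. The indicator
$\xi_{Ct}$ affects only query $t$, and raising it can only take that query
away from $j$. Thus $Z=z+\sum_tc_t\xi_{Ct}$ with $c_t\in\{0,-b_t\}$.
By~\eqref{eq:exclusive} we may replace the indicators of $C$ by
independent ones with the same means. This does not change the
distribution of any single $K_{it}$.

Do this for each cell of each bidder other than $j$ in turn. Afterwards,
the clocks of those bidders at all queries are mutually independent
exponentials, and they are independent of $j$'s randomness.

\emph{Step 2: splitting the thin queries.} Condition on $j$'s marks. The
events that $j$ wins the various queries are now independent. A light or
heavy query is won with probability $x_t$. By Lemma~\ref{lem:filter}(c), a
thin query is won with probability at least $\lambda_t/7+3K_t/7$. As
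$\psi$ is nonincreasing, we may assume equality.

Such a win is a disjoint union of one event of probability $\lambda_t/7$
and $K_t$ events of probability $3/7$. By~\eqref{eq:exclusive}, applied to
one query at a time, we may make these events independent and let each of
them contribute $b_t$.

Now remove the conditioning, and attribute each event of probability $3/7$
to the cell whose mark gave rise to it. Cell $C$ then selects at most one
query, taking $t$ with probability $2\ell_{Ct}\cdot\frac37$, and it is
independent of all other terms. We have arrived at $W$, except that $b_t$
appears in place of $\rnd{b_t}$.

\emph{Step 3: rounding the bids.} Replace every occurrence of $b_t$ by an
independent copy of $\rnd{b_t}$, and apply Jensen's inequality. \qed
\end{proof}

The \emph{load} of the bidder is $y=\sum_t\Delta(x_tb_t)$.

\begin{lemma}\label{lem:rounding}
Under $\Race$ we have $\expect[(1-Z)^+]\le F(y)$.
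\end{lemma}
\begin{proof}
Fix $\sigma\in[0,0.26]$. We show that the variables $V$ of
Lemma~\ref{lem:reduction} satisfy
\begin{equation}\label{eq:goal}
\sum_VL_\sigma(V)\le-(1+\sigma)y+D(7\sigma/6).
\end{equation}
Appendix~\ref{app:numbers} shows that
$D(-\sigma)+D(7\sigma/6)\le\frac54\sigma^2$. Lemmas~\ref{lem:structured}
and~\ref{lem:reduction} then give
$\ln\expect[(1-Z)^+]\le-y-(\sigma y-\frac54\sigma^2)$, and the best choice
of $\sigma$ proves the lemma.

\emph{Light queries.} Here
$\expect[V_t]=\frac12\Pr[V_t=\frac12]=x_tb_t$. So~\eqref{eq:basic} gives
$L_\sigma(V_t)\le-(1+\sigma)x_tb_t\le-(1+\sigma)\Delta(x_tb_t)$.

\emph{Heavy queries.} Let $m=x_tb_t>\frac16$. We claim that
$L_\sigma(V_t)\le-(1+\sigma)\Delta(m)$, and we may assume $m<1$. Take
$a=0$ if $m\ge\frac14$, and $a=\frac1{12}$ otherwise. The latter is
admissible because then
$\frac12\Pr[V_t=\frac12]=x_t-m>\frac1{12}$. It suffices to show that
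\[
\bigl[\ln(1-m)+(1+\sigma)\Delta(m)\bigr]
+\bigl[(1-\sigma)a-\ln(1+a)\bigr]\le0 .
\]
Since $\Delta(m)>\Delta(\frac16)>a$, the left side increases with
$\sigma$, so let $\sigma=0.26$. The first bracket is at most
\[
-m-\frac{m^2}2-\frac{m^3}3
+1.26\Bigl(m-\frac{7m^2}{16}+\frac{49m^3}{192}\Bigr)
\le0.26m-1.05m^2 .
\]
This is negative for $m\ge\frac14$, and it is always less than $0.017$.
For $a=\frac1{12}$ the second bracket is
$\frac{0.74}{12}-\ln\frac{13}{12}<-0.018$. The claim follows.

\emph{Thin queries.} For a cell $C$ let
\[
y_C=\sum_t\ell_{Ct}b_t,\qquad d_C=\sum_t\ell_{Ct}(1-b_t)\le y_C .
\]
A thin query satisfies
$1+\frac78x_tb_t\ge1+\frac7{16}x_t\ge(1+x_t/5)^2$. Since
$\ln(1+v)\le v/\sqrt{1+v}$ for $v\ge0$, this gives
$\Delta(x_tb_t)\le\lambda_tb_t$. Hence the thin queries contribute at most
$\sum_Cy_C$ to the load. By~\eqref{eq:basic},
\[
\sum_{t\text{ thin}}L_\sigma(V_t)
\le-\sum_{t\text{ thin}}\frac{\lambda_t\bigl(b_t+\sigma(1-b_t)\bigr)}7
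=-\sum_C\frac{y_C+\sigma d_C}7 .
\]
To obtain~\eqref{eq:goal}, it remains to prove
$\sum_CE_C\le D(7\sigma/6)$, where
\[
E_C=L_\sigma(V_C)-\frac{y_C+\sigma d_C}7+(1+\sigma)y_C .
\]
Fix $C$, and write $d=d_C$ and $m=\expect[V_C]=\frac67y_C$. We have
$\frac12\Pr[V_C=\frac12]=\frac67d$. Every admissible $a$ gives
\begin{equation}\label{eq:cell}
E_C\le D(a)-D(-m)+\sigma\bigl(y_C-d/7-a\bigr).
\end{equation}

Suppose first that the intervals fill $C$. Then $y_C+d=\frac12$,
$d\le\frac14$ and $\Pr[V_C=0]=\frac47$, so $a$ is admissible when
$a\le\frac32d$. We show that $E_C\le0$.

If $d\le\frac15$, take $a=\frac32d$. Then $(1-m)/(1+a)=\frac47$, and
\eqref{eq:cell} becomes
\[
E_C\le-\Bigl(\ln\frac74-\frac37\Bigr)+\frac\sigma2
+\frac{(9-37\sigma)\,d}{14}.
\]
Since $\ln\frac74-\frac37>0.131$, the right side is negative at $\sigma=0$
and at $\sigma=0.26$. It is linear in $\sigma$, so it is negative in
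between.

If $d>\frac15$, take $a=\frac15$ and write $d=\frac14-\varepsilon$ with
$0\le\varepsilon<\frac1{20}$. Then $m=\frac3{14}+\frac67\varepsilon$, and
by convexity
\[
D(-m)\ge D\bigl(-\tfrac3{14}\bigr)+\tfrac3{11}\cdot\tfrac67\varepsilon
\ge0.0268+0.23\varepsilon .
\]
As $D(\frac15)<0.0177$, inequality~\eqref{eq:cell} gives
\[
E_C\le0.0177-0.0268-0.23\varepsilon
+0.26\bigl(\tfrac1{70}+\tfrac87\varepsilon\bigr)
\le-0.005+0.07\varepsilon<0 .
\]

At most one cell is not filled. For that cell take $a=\frac67d$, and let
$p=m-a=\frac67(y_C-d)\ge0$ and $v=7\sigma/6$. Convexity and $D(0)=0$ give
$D(-m)\ge D(-p)+D(-a)\ge D(-p)+D(a)$. So~\eqref{eq:cell} yields
\[
E_C\le vp-D(-p)=(1+v)p+\ln(1-p)\le D(v),
\]
where the last step is $\ln w\le w-1$ at $w=(1+v)(1-p)$. This
proves~\eqref{eq:goal}. \qed
\end{proof}

\subsection{An algorithm with competitive ratio $0.532$}
\label{s:final}

It remains to choose the fractions $x_{jt}$. We use water-filling, and
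discount the bids of a bidder with load $y$ by the factor
\[
h(y)=F(y)-\int_0^\infty e^{-z}F(y+z)\,dz .
\]

\begin{lemma}\label{lem:h}
The function $h$ is positive and decreasing, $h(0)=\Gamma$, and
$h'=h+F'$. Moreover, if $u\ge0$ and $\hat y=y+\Delta(u)$, then
$\int_y^{\hat y}h(z)\,dz\ge u\,h(\hat y)$.
\end{lemma}
\begin{proof}
We have $h(0)=\Gamma$ by definition. Integration by parts gives
$h(y)=-\int_0^\infty e^{-z}F'(y+z)\,dz$. This shows that $h>0$ and that
$h'=F'+h$.

The derivative $S'(y)=\min\{2y/5,\,0.26\}$ is subadditive, so
$S(y+z)\le S(y)+S(z)+zS'(y)$. Hence
\[
F(y+z)\ge F(y)F(z)e^{-zS'(y)}\ge F(y)\bigl(F(z)-zS'(y)e^{-z}\bigr).
\]
Substituting this in the definition of $h$,
\[
h(y)\le F(y)\bigl(\Gamma+S'(y)/4\bigr)
\le\Gamma\bigl(1+S'(y)\bigr)F(y)=-\Gamma F'(y).
\]
Since $\Gamma<\frac8{15}$, it follows that
$h'\le(1-1/\Gamma)h\le-\frac78h$. Therefore
$h(z)\ge h(\hat y)e^{7(\hat y-z)/8}$ for $z\le\hat y$. Integrating over
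$[y,\hat y]$ gives the last claim, because
$\frac87(e^{7\Delta(u)/8}-1)=u$. \qed
\end{proof}

\begin{algorithm}[h]
\caption{Randomized Algorithm $\BR$}
\begin{algorithmic}[1]
\STATE Initialize $y_j=0$ for every bidder $j$.
\FORALL{queries $t$, in order of arrival,}
\STATE Let $p_j(x)=B_jb_{jt}\,h\bigl(y_j+\Delta(xb_{jt})\bigr)$ for every
$j$.
\STATE Choose a probability vector $(x_{jt})_j$ such that every $j$ with
$x_{jt}>0$ attains $\beta_t=\max_ip_i(x_{it})$. \label{step:fill}
\STATE Increase each $y_j$ by $\Delta(x_{jt}b_{jt})$.
\STATE Assign $t$ by running the next step of $\Race$ on $(x_{jt})_j$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Each $p_j$ is continuous and nonincreasing. The vector required in
step~\ref{step:fill} exists, since any maximizer of
$\sum_j\int_0^{x_{jt}}p_j$ over the simplex has the stated property.

\begin{theorem}\label{thm:main}
For all budgets, all bids and every fixed arrival order, the expected
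revenue of $\BR$ is at least $\Gamma\cdot\LP$. In particular, its
competitive ratio against an oblivious adversary is greater than $0.532$.
\end{theorem}
\begin{proof}
Let $y_j$ be the final load of $j$, and let $y_{jt}$ be its load just
after query $t$. The fractions $x_{jt}$ depend only on the input. By
Lemma~\ref{lem:rounding}, the expected revenue is therefore at least
$\sum_jB_j(1-F(y_j))$.

Let $\alpha_j=\Gamma-h(y_j)\ge0$. Since $h$ is decreasing, for all $j$
and $t$,
\[
\beta_t\ge B_jb_{jt}h(y_{jt})\ge B_jb_{jt}(\Gamma-\alpha_j).
\]
Multiply by an optimal solution $z_{jt}$ of the linear program, sum, and
use~\eqref{eq:lp}. This gives
\[
\Gamma\cdot\LP\le\sum_t\beta_t+\sum_jB_j\alpha_j .
\]
On the other hand, step~\ref{step:fill} and Lemma~\ref{lem:h} give
\[
\sum_t\beta_t=\sum_jB_j\sum_tx_{jt}b_{jt}h(y_{jt})
\le\sum_jB_j\int_0^{y_j}h(z)\,dz
=\sum_jB_j\bigl(1-F(y_j)-\alpha_j\bigr),
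\]
where the last equality uses $h=h'-F'$. Combining the last two displays
proves the theorem. \qed
\end{proof}

Step~\ref{step:fill} need not be solved exactly. If
$\sum_jx_{jt}p_j(x_{jt})\ge(1-\epsilon)\beta_t$ for every $t$, the same
proof gives the ratio $(1-\epsilon)\Gamma$. Such a vector can be found by
bisection on the water level.

\section{A Limit of the Method}
\label{s:limit}

Our analysis bounds a bidder's unspent budget by a function $F$ of its
load, and obtains the ratio from~\eqref{eq:gamma}. A better rounding rule
would give a smaller function and a larger ratio. The following statement
limits this route. It does not bound the competitive ratio of arbitrary
algorithms.

\begin{proposition}
Suppose a rounding rule assigns $t$ to $j$ with probability at most
$x_{jt}$. Suppose also that it always guarantees
$\expect[(1-Z_j)^+]\le G(y_j)$, for a continuous function $G\ge0$ of the
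load. Then
\[
1-\int_0^\infty e^{-y}G(y)\,dy\le\frac{1+e^{-2}}2<0.568 .
\]
\end{proposition}
\begin{proof}
Let $0\le c\le1$. Give one bidder $N$ queries with $b=c/N$ and $x=1$, and
$N$ queries with $b=1$ and $x=c/N$. With probability at least $1-c$ it
wins no query of the second kind, and then a fraction at least $1-c$ of
its budget is unspent. Its load tends to $2c$ as $N\to\infty$. Hence
$G(y)\ge(1-y/2)^2$ on $[0,2]$. The claim follows from
$\int_0^2e^{-y}(1-y/2)^2\,dy=(1-e^{-2})/2$. \qed
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{MSVV07}
Mehta, A., Saberi, A., Vazirani, U., Vazirani, V.:
\newblock AdWords and generalized online matching.
\newblock Journal of the ACM \textbf{54}(5) (2007)

\bibitem{Mehta13}
Mehta, A.:
\newblock Online matching and ad allocation.
\newblock Foundations and Trends in Theoretical Computer Science
\textbf{8}(4) (2013) 265--368

\bibitem{HZZ20}
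Huang, Z., Zhang, Q., Zhang, Y.:
\newblock AdWords in a panorama.
\newblock In: Proc. 61st IEEE Symposium on Foundations of Computer Science
(FOCS). (2020)

\bibitem{CHS24}
Chen, Z., Huang, Z., Sun, E.:
\newblock Stochastic online correlated selection.
\newblock In: Proc. 65th IEEE Symposium on Foundations of Computer Science
(FOCS). (2024)

\bibitem{AK09}
Ashwinkumar, B.V., Kleinberg, R.:
\newblock Randomized online algorithms for the buyback problem.
\newblock arXiv:0908.0043 (2009)

\bibitem{KVV90}
Karp, R.M., Vazirani, U.V., Vazirani, V.V.:
\newblock An optimal algorithm for on-line bipartite matching.
\newblock In: Proc. 22nd ACM Symposium on Theory of Computing (STOC).
(1990) 352--358

\bibitem{BBKTW94}
Ben-David, S., Borodin, A., Karp, R., Tardos, G., Wigderson, A.:
\newblock On the power of randomization in on-line algorithms.
\newblock Algorithmica \textbf{11}(1) (1994) 2--14

\bibitem{BJN07}
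Buchbinder, N., Jain, K., Naor, J.:
\newblock Online primal-dual algorithms for maximizing ad-auctions revenue.
\newblock In: Proc. 15th European Symposium on Algorithms (ESA). (2007)

\bibitem{KPV13}
Kapralov, M., Post, I., Vondr\'ak, J.:
\newblock Online submodular welfare maximization: Greedy is optimal.
\newblock In: Proc. 24th ACM-SIAM Symposium on Discrete Algorithms (SODA).
(2013)

\bibitem{PZ26}
Panigrahi, D., Zhang, I.:
\newblock The competitive ratio of online budgeted allocation is strictly
smaller than $1-1/e$.
\newblock arXiv:2610.41136 (2026)

\bibitem{FHTZ20}
Fahrbach, M., Huang, Z., Tao, R., Zadimoghaddam, M.:
\newblock Edge-weighted online bipartite matching.
\newblock In: Proc. 61st IEEE Symposium on Foundations of Computer Science
(FOCS). (2020)

\bibitem{BC21}
Blanc, G., Charikar, M.:
\newblock Multiway online correlated selection.
\newblock In: Proc. 62nd IEEE Symposium on Foundations of Computer Science
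(FOCS). (2021)

\bibitem{FH26}
Farhadi, A., Hajiaghayi, M.:
\newblock A 0.6-competitive algorithm for edge-weighted online bipartite
matching with free disposal.
\newblock arXiv:2611.06896 (2026)

\bibitem{GHHNYZ21}
Gao, R., He, Z., Huang, Z., Nie, Z., Yuan, B., Zhong, Y.:
\newblock Improved online correlated selection.
\newblock In: Proc. 62nd IEEE Symposium on Foundations of Computer Science
(FOCS). (2021)

\end{thebibliography}
}

\appendix

\section{The two inequalities in Lemma~\ref{lem:filter}}
\label{app:filter}

We verify~\eqref{eq:tails}. Recall that $0<x\le\frac13$ and
$1/\lambda=1/x+1/5$.

For the first inequality, Bernoulli's inequality gives
$\varphi(u)\ge1-(1/x-1)u$. Since $\pi_2\le\lambda^2$,
\[
\nu_2(\varphi)\ge1-\frac{(1-x)\lambda^2}{2x}.
\]
The right side is at least $q_2=1-(1-\lambda)/7$ exactly when
$175x(1-x)\le2(5-4x)(5+x)$, that is, when $50-205x+167x^2\ge0$. This
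quadratic decreases on $[0,\frac13]$ and equals $\frac29$ at $x=\frac13$.

The second inequality reads $x(1-\pi_0^{1/x})\ge\lambda-\pi_0\lambda/7$.
Dividing by $x$ and using $\lambda/x=1-\lambda/5$, it becomes
\[
\pi_0^{1/x}-\frac{(1-\lambda/5)\,\pi_0}7\le\frac\lambda5 .
\]
The left side is convex in $\pi_0$ and vanishes at $0$. It therefore
suffices to check the largest possible value $\pi_0=(1-\lambda)^2$, for
which we need
\begin{equation}\label{eq:second}
7(1-\lambda)^{2/\lambda-2/5}\le1.4\lambda+(1-\lambda/5)(1-\lambda)^2 .
\end{equation}
We have
\[
\Bigl(\frac2\lambda-\frac25\Bigr)\ln(1-\lambda)
\le-\Bigl(\frac2\lambda-\frac25\Bigr)
\Bigl(\lambda+\frac{\lambda^2}2+\frac{\lambda^3}3\Bigr)
\le-2-0.6\lambda .
\]
Since $7e^{-2}<0.95$ and $e^{-v}\le1-v+v^2/2$ for $v\ge0$, the left side
of~\eqref{eq:second} is at most $0.95-0.57\lambda+0.2\lambda^2$. The right
side equals $1-0.8\lambda+1.4\lambda^2-0.2\lambda^3$, which is at least
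$1-0.8\lambda+1.3\lambda^2$. The difference is thus at least
$0.05-0.23\lambda+1.1\lambda^2$. This is positive, because its
discriminant is negative.

\section{Two numerical estimates}
\label{app:numbers}

We first prove the bound used in Lemma~\ref{lem:rounding}. Let
$0\le\sigma\le0.26$ and $v=7\sigma/6$. The Taylor series of the logarithm
gives
\[
D(-\sigma)\le\frac{\sigma^2}2+\frac{\sigma^3}3
+\frac{\sigma^4}{4(1-\sigma)},\qquad
D(v)\le\frac{v^2}2-\frac{v^3}3+\frac{v^4}4 .
\]
The cubic terms have a nonpositive sum, and the quartic terms sum to at
most $0.81\sigma^4\le0.055\sigma^2$. Hence
$D(-\sigma)+D(v)\le(\frac{85}{72}+0.055)\sigma^2\le\frac54\sigma^2$.

Finally we evaluate
$\Gamma=\frac12+\int_0^\infty e^{-2y}(1-e^{-S(y)})\,dy$. The range
$y\ge0.65$ contributes exactly
\[
\frac{e^{-1.3}}2-\frac{e^{-1.3845}}{2.26}=0.02544\ldots
\]
On $[0,0.65]$ we have $S\le0.0845$, so $0.957\,S\le1-e^{-S}\le S$. Also
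\[
\int_0^{0.65}e^{-2y}\,\frac{y^2}5\,dy
=\frac{1-3.145\,e^{-1.3}}{20}=0.00714\ldots
\]
This range therefore contributes between $0.00683$ and $0.00715$. Adding
the two parts gives $0.5322<\Gamma<0.5327$.

\end{document}
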